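# Disjoint Paths in $2^{O(k^2)}n^{O(1)}$ time on every proper minor-closed class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cho, Oh and Wiederrecht recently extended the $2^{O(k^2)}$ parameter dependence of Planar Disjoint Paths to graphs on a fixed surface. We extend it to all graphs that exclude a fixed minor. For these graphs, the best previous dependence on $k$ was doubly exponential. The main step is an algorithm for surfaces with vortices.

## 1. Introduction

An instance of Disjoint Paths is an undirected $n$-vertex graph $G$ with $2k$ distinct *terminals* $s_1,t_1,\dots,s_k,t_k$. A *solution* is a family of $k$ vertex-disjoint paths, the $i$th joining $s_i$ to $t_i$.

**Previous results.**

- *General graphs.* For fixed $k$ the problem is solvable in cubic time [18], and even in almost-linear time [13]. The best dependence on $k$ is given by the $2^{2^{\mathrm{poly}(k)}}n^2$ algorithm of Cavallaro, Gorsky, Kreutzer, Thilikos and Wiederrecht [3]. Their bound becomes single-exponential if the terminal set has bounded bidimensionality, which can fail already in planar graphs.
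- *Planar graphs.* Lokshtanov, Misra, Pilipczuk, Saurabh and Zehavi [14] obtained time $2^{O(k^2)}n^{O(1)}$; see also [22]. Cho, Oh and Oh [4] improved this to $2^{O(k^2)}n$.
- *Euler genus $g$.* Cho, Oh and Wiederrecht [5] obtained time $2^{O(k^2+g^2)}n$, together with kernels of size $2^{O(k+g)}$ and $\mathrm{poly}(k+g+\mathrm{tw})$.

To my knowledge, no single-exponential algorithm was known even for a planar graph with one vortex of bounded width. Deleting irrelevant vertices and running the usual dynamic program does not give one, because the treewidth may remain exponential in $k$ [2].

**New results.**

**Theorem 1.** For every graph $H$ there is a constant $c_H$ such that Disjoint Paths on $H$-minor-free graphs can be solved deterministically in time $2^{c_Hk^2}n^{c_H}$.

Every class of bounded genus excludes a minor, whereas $K_6$-minor-free graphs can have genus $\Omega(n)$. So Theorem 1 replaces the genus hypothesis of [5] by a much weaker one and keeps the best dependence on $k$ known for planar graphs. The problem becomes polynomial on every proper minor-closed class for $k=O(\sqrt{\log n})$. In particular, it has a kernel with $2^{O(k^2)}$ vertices there.

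The core is the following theorem. Presentations are defined in Section 2; they describe a graph of Euler genus $g$ with $b$ vortices of width less than $d$.

**Theorem 2.** Fix $d$. Given a $(g,b,d)$-presentation of $G$, Disjoint Paths can be solved in time $2^{O((g+b+1)(k+g+b)^2)}n^{O(1)}$.

We do not extend the linear dependence on $n$ or the kernel sizes of [5]. For graphs embedded in a fixed surface, their algorithm remains faster.

**Method.** The algorithms in [4, 5, 14] guess the homology class of a solution and realize it by Schrijver's algorithm [21]. This does not suffice for vortices, which a solution may enter arbitrarily often.

We use Schrijver's algorithm only to compute a *reference routing* for the few subpaths that travel far from the vortices. We then show that these subpaths need to differ from the reference only near the vortices and along curves that the reference almost saturates. Such a curve may contain $2^{\Theta(k)}$ vertices, but the paths can behave on it in only $2^{O(k^2)}$ ways. Finally, we run a dynamic program over a tree decomposition whose bags are built from boundedly many such curves. Large bags with few possible traces are used, for a different purpose, in [15, 17].

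## 2. Definitions and cited results

A *linkage* is a union of disjoint paths, where one-vertex paths are allowed. Its *pattern* is the set of pairs of ends of its paths. Linkages with the same pattern are *equivalent*.

A *$(g,b,d)$-presentation* of $G$ is an edge-disjoint union $G=G_0\cup G_1\cup\dots\cup G_b$ with the following properties.

- $G_0$ is embedded in a closed surface $\Sigma$ of Euler genus at most $g$.
- The *vortices* $G_1,\dots,G_b$ are vertex-disjoint, and may be empty.
- There are disjoint closed discs $D_1,\dots,D_b\subseteq\Sigma$ such that $D_i$ meets $G_0$ exactly in $V(G_i)\cap V(G_0)$. These vertices $u_1,u_2,\dots$ lie in this order on $\partial D_i$.
- $G_i$ has a path decomposition $X_1,X_2,\dots$ with $u_j\in X_j$ and $|X_j|\le d$.

Let $\Gamma$ be the free group on $x_1,\dots,x_k$. Its *letters* are the $x_i^{\pm1}$, and $|y|$ denotes reduced length. Its Cayley graph is a tree with metric $\mathrm{dist}(y,y')=|y^{-1}y'|$.

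We use six known results.

**(T1)** [18] For fixed $k$, Disjoint Paths is solvable in time $O(n^3)$.

**(T2)** [20] There is a function $\lambda$ with the following property. If a linkage with at most $j$ ends spans a graph of treewidth greater than $\lambda(j)$, then the graph contains a different, equivalent linkage.

**(T3)** [16; see also 3, Theorem 4.10] There is a constant $c$ with the following property. Consider a linkage of at most $m$ paths in a graph embedded with Euler genus at most $g$. Suppose that $v$ is surrounded by $c^{m+g}$ disjoint cycles that bound nested discs containing no end of the linkage. Then some equivalent linkage avoids $v$.

**(T4)** [22, Proposition 4.37] Let $M$ be a plane graph of treewidth less than $\tau$, and let $X\subseteq V(M)$. Suppose that $M$ has radial diameter at least $7(|X|+1)(\tau+5)^2$, where distinct vertices on a common face have radial distance one. Then one can find in polynomial time an edge $e$ such that every linkage of $M$ with all ends in $X$ has an equivalent linkage in $M-e$.

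**(T5)** [21, Section 2] Suppose we are given a weakly connected digraph with a node $o$ and, for each arc $a$, an element $\phi(a)\in\Gamma$ and an explicitly listed set $\Gamma_a$ of reduced words closed under taking segments. In polynomial time one can find a map $f$ from the nodes to $\Gamma$ with $f(o)=1$ and $f(u)^{-1}\phi(a)f(v)\in\Gamma_a$ for every arc $a=(u,v)$, or decide that none exists.

**(T6)** For every $H$ there is $\eta$ such that, given an $H$-minor-free graph, one can compute in polynomial time a rooted tree decomposition $(T,(V_t))$ of adhesion at most $\eta$ and, for each node $t$:

- a set $A_t\subseteq V_t$ of at most $\eta$ *apices*;
- an $(\eta,\eta,\eta)$-presentation of the torso at $t$ minus $A_t$.

Moreover, for each child $t'$ of $t$, the set $(V_t\cap V_{t'})\setminus A_t$ has at most three vertices or lies in one bag of a vortex.

This is the structure theorem [19] in the form of [7, Theorem 4], which is obtained by applying the local structure theorem recursively. For polynomial-time algorithms see [6, 10, 11].

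We also use three standard facts.

**(F1)** If each of $w$ disjoint connected subgraphs meets each of $w$ disjoint paths, the treewidth is at least $w-1$.

**(F2)** If a finite graph drawn in a closed disc separates two points, then one of its components does.

**(F3)** Given a planar graph and an integer $q$, one can in polynomial time find a $q\times q$ grid minor or conclude that the treewidth is $O(q)$ [12].

## 3. Normal form

Sections 3–9 prove Theorem 2. Implicit constants may depend on $d$, except in exponents of $n$. It suffices to solve the decision problem, since the paths can then be found by deleting edges one at a time.

First give every $u_j$ an edge in $G_0$, adding a pendant edge if necessary. Subdivide each edge of $G_0$ once near each end of the form $u_j$, and call the new vertex $p$ a *port*. Remove $u_j$ from $G_0$, move the edge $u_jp$ into the vortex, and enlarge the disc so that its boundary passes through the ports.

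The vortex now has one bag $X_p=X_j\cup\{p\}$ per port, and we increase $d$ by one. A port is a non-terminal with exactly one edge in $G_0$ and one in a vortex.

Let $\hat G$ be obtained from $G_0$ by placing a *centre* in each disc $D_i$ and joining it to all ports on $\partial D_i$. Each vortex attaches to a single component of $\hat G$, so we can treat the components, with their vortices, separately. We reject if a terminal pair is separated, and we discard parts without terminals. If a component has no vortex, we declare one of its vertices to be a vortex and normalize it as above.

Finally, we replace $\Sigma$ by the surface defined by the embedding scheme of $\hat G$. This does not increase the Euler genus. Thus $\hat G$ is connected and cellularly embedded, and $b\ge1$. Put
$$\kappa=k+g+b.$$

*Faces* are faces of $\hat G$. A face incident with a centre has *level* $0$. In general, the level of a face is its distance from the level-0 faces, where one step joins two faces sharing a vertex.

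Let $U_i$ be the union of the closed faces of level at most $i$. Let $B_i$ be the subgraph formed by the edges that have a face of level $i$ on one side and a face of level $i+1$ on the other. Levels around a vertex differ by at most one. Hence:

- $B_i$ is the frontier of $U_i$, and all its degrees are even;
- $U_i\subseteq\operatorname{int}U_{i+1}$, so the $B_i$ are pairwise disjoint;
- each disc $D_j$ lies in $\operatorname{int}U_0$.

Write $B=\bigcup_iB_i$.

## 4. Few subpaths travel far from the vortices

The *arcs* of a solution $\mathcal L$ are the components of $\mathcal L\cap G_0$. Each is a path whose ends are ports or terminals. Put $w=\lambda(4d)+2$ and $r=3w$; these are constants. An arc is *far* if it is not contained in $U_r$.

**Lemma 3.** There is $m=O(\kappa)$ such that every yes-instance has a solution with at most $m$ far arcs.

*Proof.* In the spirit of [1, 9], choose a solution $\mathcal L$ with the fewest edges outside $B$.

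*Mark* each terminal in $G_0$. For each terminal in a vortex, mark one port whose bag contains it. An arc is *plain* if it contains no mark. At most $2k$ arcs are not plain.

Let $\Sigma^\circ$ be $\Sigma$ minus the interiors of the discs $D_i$. A *window* is a closed disc $\Delta\subseteq\Sigma^\circ$ without marks whose boundary consists of either

- one plain arc and one segment of $\partial\Sigma^\circ$, or
- two plain arcs and two such segments, alternately.

The segments are the *feet* of the window.

**Claim A.** No window $\Delta$ contains $w$ arcs that all have an end on the same foot and all meet the same connected set $C\subseteq\Delta\setminus U_w$.

Suppose otherwise. Let $\mathcal L_\Delta$ be the linkage formed by the edges of $\mathcal L$ that are drawn in $\Delta$ or have both ends in the bag of a port on a foot.

All vertices of $\mathcal L$ in $\Delta$ are inner vertices of $\mathcal L_\Delta$. An end of $\mathcal L_\Delta$ is therefore a vortex vertex that is a terminal or has a solution edge outside $\mathcal L_\Delta$. In both cases it also lies in the bag of a port off the feet. The bags containing a vertex are consecutive, so it lies in the bag of an end port of a foot. Thus $\mathcal L_\Delta$ has at most $4d$ ends.

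For $1\le i\le w$, the graph $B_i\cap\Delta$ separates $C$ from the given foot. By (F2), one of its components $Q_i$ does so. Hence $Q_i$ meets all $w$ arcs.

In $\mathcal L_\Delta\cup Q_1\cup\dots\cup Q_w$, contract all edges of $\mathcal L_\Delta\cap B$. Then contract the vertices outside $\mathcal L_\Delta$ into it along the $Q_i$. The images of the $Q_i$ remain disjoint, as do the images of the arcs. By (F1), the resulting graph has treewidth greater than $\lambda(4d)$. It is spanned by the image of $\mathcal L_\Delta$.

By (T2) there is a different equivalent linkage, which must omit an edge of that image. Undo the contractions. We obtain a linkage equivalent to $\mathcal L_\Delta$ whose edges outside $B$ form a proper subset of those of $\mathcal L_\Delta$. It meets the rest of $\mathcal L$ only in its ends. Substituting it contradicts the choice of $\mathcal L$, proving Claim A.

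**Claim B.** Let $P$ be an arc on the boundary of a window $\Delta$, and let $z$ be a point of $P\setminus U_i$, where $i\ge1$. Then $z$ is joined to another arc in $\Delta$ by a connected subset of $\Delta\setminus U_{i-1}$.

Let $W$ be the component of $\Delta\setminus U_i$ containing $z$. Its closure $\overline W$ misses $U_{i-1}$. Suppose that $\overline W$ meets no arc other than $P$. Then it misses the feet and the other boundary arc, if there is one. Together these form a connected set containing both ends of $P$.

By (F2), some component $Q$ of the graph $\overline W\setminus W\subseteq B_i$ separates $z$ from this set. So $Q$ meets $P$ on both sides of $z$. Replace the part of $P$ between its first and last vertices in $Q$ by a path in $Q$. The removed part starts in $B_i$ and leaves $U_i$, so it has an edge outside $B$. This contradicts the choice of $\mathcal L$, proving Claim B.

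Call a plain arc *trivial* if it bounds a window with one foot. Every trivial arc lies in $U_{2w}$. Otherwise, $w-1$ applications of Claim B give $w$ nested trivial arcs joined by a connected set outside $U_w$, contrary to Claim A.

Now cut $\Sigma^\circ$ along all non-trivial plain arcs. Give a piece $\Pi$ with $s$ arc sides the weight $\chi(\Pi)-s/2$. The weights sum to $\chi(\Sigma^\circ)\ge2-g-b$. A piece with $s\ge1$ has weight at most $-s/6$, unless it is a disc with $s\le2$. A disc with $s=1$ contains a mark, and an unmarked disc with $s=2$ is a window. So only $O(\kappa)$ arc sides lie on pieces that are not windows.

The non-trivial plain arcs therefore form $O(\kappa)$ sequences $P_1,P_2,\dots$ in which consecutive arcs bound a window whose other arcs are all trivial.

Suppose that $P_j$ is far and that $P_{j+w-1}$ exists. Apply Claim B in the successive windows, starting with $i=3w$. All the resulting connected sets avoid $U_{2w}$, and hence all trivial arcs. So they reach $P_{j+1},\dots,P_{j+w-1}$ in turn. This contradicts Claim A for the union of these windows. Each sequence thus has fewer than $w$ far arcs. ∎

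## 5. Bounding the levels

**Lemma 4.** There is $\Lambda=2^{O(\kappa)}$ with the following property. If some face has level greater than $\Lambda$, we can find in polynomial time a non-empty set of edges outside $U_r$ whose deletion preserves the answer.

*Proof.* A shortest sequence of faces from level $0$ to that face gives a curve $\gamma$ that meets each $B_i$, $i\le\Lambda$, in exactly one vertex. At this vertex, an odd number of edges of $B_i$ lie on each side of $\gamma$. Decomposing $B_i$ into cycles, we find a cycle that crosses $\gamma$ exactly once.

Take one such cycle for each $i$ with $r<i\le\Lambda$. Discard the at most $g$ one-sided cycles and the at most $2k$ cycles through terminals. Cut $\Sigma$ along the remaining ones.

Every piece with just one boundary circle contains an end of $\gamma$, so there are at most two such pieces. The Euler characteristics of the pieces sum to at least $2-g$. Hence only $O(\kappa)$ boundary circles lie on pieces other than annuli free of terminals and centres.

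Gluing consecutive annuli gives an annulus $A$ free of terminals and centres. It contains concentric cycles $C_1,\dots,C_N$ with $N=\Omega(\Lambda/\kappa)$, and is bounded by $C_1$ and $C_N$. Every component of $U_r$ contains a centre and misses these cycles, so $A\cap U_r=\emptyset$.

Let $G_A$ be the plane graph drawn in $A$, and let $q=\lceil c^{m+g}\rceil$ with $c$ from (T3). Apply (F3) to $G_A$ with parameter $10q$.

*Case 1: we find a grid minor.* It gives three disjoint discs in the sphere, each containing $q$ concentric cycles around a vertex. One of these discs contains neither hole of $A$. Let $v$ be its central vertex.

If the instance is solvable, take a solution from Lemma 3 and delete its non-far arcs from $G_0$. These lie in $U_r$, so the cycles survive. By (T3), the far arcs can be rerouted in the remaining graph to avoid $v$. Hence we may delete all edges at $v$.

*Case 2: $G_A$ has treewidth less than $\tau=O(q)$.* By (F1) and Menger's theorem, at most $\tau$ vertices separate $C_1$ from $C_{\tau+1}$ within the annulus between them. The same holds at the other end of $A$. Let $X$ be the union of the two separators.

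Since the embedding is cellular, $C_{\tau+2},\dots,C_{N-\tau-1}$ lie in one component of $G_A-X$. Let $M$ be induced by this component and its neighbours. Then $M$ contains no terminal and is attached to the rest of $G$ only at $X$. Its radial diameter is at least $N-2\tau-3$.

Choose $\Lambda$ to be a sufficiently large multiple of $\kappa\tau^3$. Then (T4) gives an edge that can be deleted. ∎

Apply Lemma 4 exhaustively, restoring the normal form after each deletion. From now on, all levels are at most $\Lambda$.

## 6. Reference routings

A *labelling* $\phi$ assigns an element of $\Gamma$ to each directed dual edge of $\hat G$, with inverse elements on opposite directions. A *potential* is a map $f$ from faces to $\Gamma$. It acts by
$$\phi^f(e)=f(F)^{-1}\phi(e)f(F')$$
for each dual edge $e$ from $F$ to $F'$.

At each vertex $v$ of $\hat G$, fix a small loop around $v$. It passes through *corners* $c_0,\dots,c_{\deg v}$, where the first and last are two copies of the same corner. Let $F(c)$ be the face containing $c$, and let $\phi(c)$ be the product of the labels along the loop from $c_0$ to $c$.

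The *poles* are the centres and the terminals in $G_0$. The *base faces* are the faces $F(c_0)$ at the centres. A potential is *based* if it equals $1$ on the base faces.

A labelling is *flat* if $\phi(c_{\deg v})=1$ at every vertex $v$ that is not a pole. Potentials preserve flatness. A flat labelling is *admissible* if, for any two corners $c,c'$ at a vertex $v$,
$$|\phi(c)^{-1}\phi(c')|\le\begin{cases}1&\text{if }v\in V(G_0),\\ 2m&\text{if }v\text{ is a centre.}\end{cases}\tag{1}$$

Consider a solution with at most $m$ far arcs. Extend each far arc from its port ends to the corresponding centres, and choose a transverse direction along it. If the arc belongs to the $i$th path, label the dual edges crossing it in that direction by $x_i$. Label the dual edges that cross no extended arc by $1$. The resulting labelling $\psi$ is admissible. Orientability of $\Sigma$ is not needed.

**Lemma 5.** In time $2^{O(\kappa^2)}n^{O(1)}$ we can list $2^{O(\kappa^2)}$ admissible labellings such that every $\psi$ as above equals $\phi^f$ for a listed $\phi$ and a based potential $f$.

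*Proof.* This is the usual enumeration of homology classes [21].

The radial graph of $\hat G$ has a node for each vertex and each face, and an edge for each corner. It is connected, and every node is within distance $2\Lambda+2$ of a centre. Its diameter is therefore $O(b\Lambda)$.

Take a breadth-first tree of the radial graph. By the tree–cotree construction, we can add at most $g$ edges so that the complement is an open disc. Repeatedly prune leaves other than poles and base faces. The resulting graph $K$ has $2^{O(\kappa)}$ edges, and $\Sigma\setminus K$ is an open disc.

Call the poles, the base face nodes and the nodes of degree other than two *branch points*. Then $K$ consists of $O(\kappa)$ paths between branch points. Cutting along $K$ gives a polygon with $O(\kappa)$ sides.

Any system of internally disjoint curves between poles, each with a transverse direction and a generator, defines a flat labelling: read the crossings along each dual edge. An isotopy fixing the branch points changes this labelling by a based potential, since the labelling changes only when a curve passes over a face node. Deleting a curve that bounds a disc inside the polygon also changes it by a based potential.

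The extended far arcs visit each non-pole vertex at most once. After a small perturbation, they avoid branch points except at their ends and cross $K$ at most $|E(K)|$ times. In the polygon they become non-crossing chords. Remove chords with both ends on one side by isotopy, innermost first. Delete chords with both ends at one vertex of the polygon.

The remaining system is determined, up to isotopy, by the number of chords between each pair of sides or vertices of the polygon. The pairs that occur form a non-crossing graph on $O(\kappa)$ cyclically ordered points. There are $2^{O(\kappa)}$ such graphs, each with $O(\kappa)$ edges, and each multiplicity is $2^{O(\kappa)}$. This gives $2^{O(\kappa^2)}$ chord systems.

For each system that glues to at most $m$ curves between poles, try all of the at most $(2k)^m$ choices of generators and transverse directions. For each resulting labelling, use (T5) to search for a based potential that enforces (1). To do so, identify the base faces into one node $o$, and use one arc for each pair of corners at a common vertex. The allowed sets are balls in $\Gamma$ of size $2^{O(\kappa\log\kappa)}$.

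Whenever the search succeeds, list the transformed labelling. It succeeds for the class of $\psi$, because $\psi$ is admissible. ∎

A *walk* is a sequence $F_0,v_1,F_1,\dots,v_\ell,F_\ell$ with $v_i\in V(G_0)$, together with corners $a_i,a_i'$ at $v_i$ lying in $F_{i-1}$ and $F_i$, respectively. For an admissible $\phi$, put
$$\alpha_i=\phi(a_i)^{-1}\phi(a_i').$$

**Lemma 6.** There is $L_0=2^{O(\kappa)}$ such that $|\alpha_1\cdots\alpha_\ell|\le L_0$ for every walk without repeated faces or vertices.

*Proof.* At most $2|V(K)|$ steps of the walk meet $K$, and each contributes length at most one. The stretches outside these steps lie in the disc $\Sigma\setminus K$.

This disc contains no pole. By flatness, the product of the labels along a curve in it depends only on the ends of the curve. Join the ends of a stretch by a curve that follows a shortest radial path towards $K$, runs along the boundary of the disc, and follows another shortest radial path.

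This curve passes $O(\Lambda+|E(K)|)$ vertices. By (1), each passage contributes length at most $4m$. Summing over the $O(|V(K)|)$ stretches proves the lemma. ∎

## 7. Potentials with few traces

Fix a listed labelling $\phi$. For a potential $f$, a corner $c$ and a vertex $v\in V(G_0)$, define
$$f[c]=\phi(c)f(F(c)),\qquad Z_f(v)=\{f[c]:c\text{ is a corner at }v\}.$$
For corners $c,c'$ at one vertex,
$$\phi^f(c)^{-1}\phi^f(c')=f[c]^{-1}f[c'],\qquad |f(F(c))|=\mathrm{dist}(\phi(c),f[c]).\tag{2}$$

Call $f$ *valid* if every $Z_f(v)$ has diameter at most one, that is, if it is a vertex or an edge of the Cayley tree. The constant potential $1$ is valid. Call a face *near* if its level is at most $r+1$, and put
$$h=4m+2r+2=O(\kappa).$$

Suppose that $\psi=\phi^{f^*}$, where $\psi$ comes from a solution and $f^*$ is based. Then $f^*$ is valid. At a centre we have $f^*(F(c))=\phi(c)^{-1}\psi(c)$, so $|f^*|\le4m$ on level $0$. By (2), the values of $|f^*|$ on two faces sharing a vertex of $G_0$ differ by at most two. Hence $|f^*|\le h$ on near faces.

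Among the valid potentials that agree with $f^*$ on all near faces, let $f$ minimize $\sum_F|f(F)|$. This choice is analogous to Schrijver's smallest pre-feasible function [21]. Along a walk, write
$$\beta_i=f(F_{i-1})^{-1}\alpha_if(F_i).$$
By validity, $|\beta_i|\le1$.

**Lemma 7.** Every face $F$ satisfies $|f(F)|\le h$. If $f(F)\ne1$, there is a walk from $F$ with the following properties:

- it repeats no face or vertex;
- its last face is near, and no earlier face is;
- the $\beta_i$ are letters that form a reduced word.

*Proof.* Call $v$ *displaced* if $Z_f(v)$ is an edge different from $Z_1(v)$. Then $Z_1(v)$ lies on one side of that edge in the Cayley tree. Write $Z_f(v)=\{y,y'\}$, with $y$ on the side of $Z_1(v)$. A corner $c$ at $v$ is *inner* if $f[c]=y$ and *outer* if $f[c]=y'$.

Form a digraph on the faces and displaced vertices. It has an edge $F(c)\to v$ for each inner corner $c$ at $v$, and an edge $v\to F(c')$ for each outer corner $c'$ at $v$. Along $F(c)\to v\to F(c')$ we have
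$$|f(F(c'))|=\mathrm{dist}(\phi(c'),y)+1\ge \mathrm{dist}(\phi(c),y)=|f(F(c))|.$$

The geodesics from $\phi(c)$ and $\phi(c')$ to $y'$ both end with the edge $yy'$. So the letter $\beta=y^{-1}y'$ of this step is the last letter of $f(F(c'))$, and it does not cancel the last letter of $f(F(c))$. Consequently, along any directed path, $|f|$ is non-decreasing and the $\beta_i$ form a reduced word.

Let $f(F)\ne1$, and let $S$ be the set of faces reachable from $F$. If $S$ contains a near face, a shortest directed path to a near face proves both assertions for $F$.

Otherwise, delete the last letter of $f(F')$ for every $F'\in S$. This moves $f[c]$ one step towards $\phi(c)$ at each corner of a face in $S$. We check that the new potential is valid at every $v$. Note first that all corners at $v$ that move away from a common value $y$ move to the same neighbour of $y$, because $Z_1(v)$ has diameter at most one.

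- If $Z_f(v)$ is a single vertex, this observation suffices.
- If $Z_f(v)=Z_1(v)$ is an edge, all values stay in that edge.
- If $v$ is displaced and no inner corner moves, all values stay in $\{y,y'\}$.
- If $v$ is displaced and some inner corner moves, then the faces of all outer corners lie in $S$. These corners all move to $y$. The new values lie among $y$ and one of its neighbours.

The new potential is valid and unchanged on near faces. This contradicts minimality. ∎

The algorithm does not know $f$, so we make a definition that depends only on $\phi$. Put $L=L_0+2h$. A *chain* is a walk of length $0\le\ell\le L$ such that

- $F_\ell$ is near and no earlier face is; and
- there are $y_0,\dots,y_\ell\in\Gamma$, each of length at most $h$, for which the elements $y_{i-1}^{-1}\alpha_iy_i$ are letters forming a reduced word.

A face is *active* if a chain starts at it. Near faces are active. We can find all active faces, and one chain for each, by breadth-first search on triples consisting of a face, a value $y_i$ and the preceding letter. This takes time $2^{O(\kappa\log\kappa)}n^{O(1)}$.

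**Lemma 8.** We have $f(F)=1$ on every inactive face. For any chain, we can list $2^{O(\kappa^2)}$ candidates for the values $f(F_i)$ and $Z_f(v_i)$ along it, one of which is correct.

*Proof.* By Lemma 6, the walk in Lemma 7 has length
$$\ell=|\beta_1\cdots\beta_\ell|\le|\alpha_1\cdots\alpha_\ell|+2h\le L.$$
It is therefore a chain, with $y_i=f(F_i)$. This proves the first assertion.

Now take any chain. Its definition gives $|\alpha_1\cdots\alpha_\ell|\ge\ell-2h$. Guess $f(F_0)$ and $f(F_\ell)$. They determine
$$\beta_1\cdots\beta_\ell=f(F_0)^{-1}\alpha_1\cdots\alpha_\ell f(F_\ell),$$
whose reduced length is at least $\ell-4h$.

The sequence $\beta_1,\dots,\beta_\ell$ thus arises from this known reduced word by inserting at most $4h$ symbols, each a letter or $1$. There are at most $((L+1)(2k+1))^{4h}$ ways to do so. The sequence determines every $f(F_i)$.

It also determines $Z_f(v_i)$ whenever $\beta_i\ne1$, since we then know two distinct elements of this set. For each of the at most $4h$ other indices, there are $2k+1$ possibilities. As $h=O(\kappa)$ and $L=2^{O(\kappa)}$, the total is $2^{O(\kappa^2)}$. ∎

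## 8. Bags covered by few rooted paths

Chains may cross and need not form a forest. We therefore adapt the tripod decomposition of [8] to arbitrary rooted paths.

**Lemma 9.** Let $R$ be a connected graph embedded with Euler genus at most $g'$. Let $\rho$ be a vertex, and for every vertex $x$ let $T_x$ be a path from $x$ to $\rho$. In polynomial time we can find a tree decomposition of $R$ in which each bag is covered by $O(g'+1)$ specified paths $T_x$.

*Proof.* Assume that the embedding is cellular. The closed walks $T_u+uv+T_v$, for $uv\in E(R)$, generate the cycle space over $\mathbb Z_2$. So at most $g'$ of them generate the first $\mathbb Z_2$-homology group of the surface.

Their union $R_0$, taken to include $\rho$, is connected and carries all this homology. Hence all its faces are discs. Collapsing $R_0$ to a point turns the surface into a wedge of spheres, so $R/R_0$ is planar. We will add $V(R_0)$ to every bag. We may thus assume that $R$ is planar and, after simplifying it and adding edges, that it is a triangulation.

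We recurse on tuples $(C;Y_1,\dots,Y_j)$ with $1\le j\le3$ such that

- the sets $Y_i$ are disjoint, connected and pairwise adjacent, and each is covered by three of the given paths;
- $C$ is a component of $R-\bigcup_iY_i$ that is adjacent to every $Y_i$ and does not contain $\rho$.

We start with $(R-\rho;\{\rho\})$. Give the vertices of $Y_i$ colour $i$. Give $x\in C$ the colour of the first vertex of $T_x$ outside $C$.

We claim that some clique meeting $C$ contains all $j$ colours. This is clear for $j=1$. For $j=2$, take a bichromatic edge on a path from $Y_1$ through $C$ to $Y_2$.

For $j=3$, extend the $Y_i$ to a partition of $V(R)\setminus C$ into three connected sets, and contract a spanning tree of each. The resulting plane multigraph has faces of length at most three. It contains a triangle $O$ on the three contracted vertices. By Sperner's parity argument, there is a trichromatic face on the side of $O$ containing $C$.

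This face has a vertex in $C$. Otherwise the face, the set $C$ and the other side of $O$ could each be joined to the three contracted vertices, giving a plane drawing of $K_{3,3}$. This proves the claim.

Take such a clique with at most three vertices. For each of its vertices $x\in C$, take the initial segment of $T_x$ inside $C$. Their union $Y$ is connected, is adjacent to every $Y_i$, and is covered by three paths. Create the bag $Y\cup\bigcup_iY_i$.

Every component $C'$ of $C-Y$ is adjacent to $Y$. It is adjacent to at most two of the $Y_i$, since $R$ has no $K_5$ minor. Recurse on $C'$ with the sets adjacent to it, and attach the resulting bags below the current one. This gives a tree decomposition whose bags are each covered by twelve paths. ∎

## 9. Proof of Theorem 2

Call a vertex of $G$ *near* if it lies in a vortex or in $U_r$. All faces at a near vertex of $G_0$ are near. For each listed $\phi$, consider the following system of constraints.

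**The system.** Its variables are:

- an element $f(F)\in\Gamma$ for each face;
- a vertex or edge $Z(v)$ of the Cayley tree for each $v\in V(G_0)$;
- a colour in $\{1,\dots,k\}$ for each vertex of $G$;
- a set $J$ of edges of $G$ with both ends near.

Put $\varepsilon(v)=|Z(v)|-1$ if $v$ is a port. Put $\varepsilon(v)=|\phi(c_{\deg v})|$ at the other vertices of $G_0$, and $\varepsilon(v)=0$ elsewhere. The constraints are:

1. $f[c]\in Z(v)$ for every corner $c$ at $v\in V(G_0)$, and $Z(v)=Z_f(v)$ if $v$ is a port.
2. If $Z(v)$ is an edge labelled $x_i^{\pm1}$, then $v$ has colour $i$. The terminals $s_i$ and $t_i$ have colour $i$.
3. Both ends of each edge of $J$ have the same colour.
4. $\deg_J(v)+\varepsilon(v)$ is odd if and only if $v$ is a terminal.

**A satisfying assignment gives a solution.** Let $E_f$ be the set of edges of $G_0$ whose duals have non-trivial labels in $\phi^f$. By (2) and constraints 1 and 2, the ends of each such edge have the same colour.

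We also have $\deg_{E_f}(v)\equiv\varepsilon(v)\pmod2$. At a port, this follows from flatness and constraint 1. At any other vertex of $G_0$, it holds because $\phi^f(c_{\deg v})$ is conjugate to $\phi(c_{\deg v})$.

Thus the components of $E_f\triangle J$ are monochromatic, and its odd-degree vertices are exactly the terminals. The component of $s_i$ contains another odd-degree vertex of colour $i$, which must be $t_i$. These components contain the required disjoint paths.

**A solution gives a satisfying assignment.** Take a solution from Lemma 3. Take $\phi$ and $f^*$ from Lemma 5, and the minimal potential $f$ from Section 7. Set $Z=Z_f$, and let $J$ consist of the solution edges not on far arcs.

Colour each near vertex of the solution by the index of its path. Colour any other vertex by the label of $Z(v)$ if this is an edge, and by $1$ otherwise. Call this the *intended assignment*.

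At a near vertex of $G_0$ we have $Z_f(v)=Z_{f^*}(v)$. This set is an edge exactly when $v$ lies on a far arc, and it then has that arc's label.

A terminal $v\in\{s_i,t_i\}$ that is not near is an end of a far arc. So $\phi^f(c_{\deg v})$ is a conjugate of $x_i^{\pm1}$ of length at most one, and $v$ receives colour $i$.

Finally, at every vertex, $\varepsilon(v)$ has the parity of the number of incident far-arc edges. Hence all four constraints hold.

**Solving the system.** Let $R$ consist of $\hat G$ together with

- a node in each face, joined to the incident vertices of $G_0$;
- edges between consecutive ports along each $\partial D_i$;
- edges from one centre $\rho$ to the other centres.

The first two additions can be drawn in $\Sigma$, so $R$ has an embedding of Euler genus at most $g+2b$.

Call a node *idle* if it is an inactive face, or a vertex of $G_0$ all of whose faces are inactive. By Lemma 8, the intended values at idle nodes are known.

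For a centre $x$, let $T_x$ go directly to $\rho$. For any other node $x$, construct $T_x$ as follows.

1. Follow a path towards $\rho$ up to its first non-idle node.
2. If that node is a vertex, step to an incident active face.
3. Follow a chain to a near face.
4. Descend through at most $r+1$ levels, then go through a port and a centre to $\rho$.

Shorten the result to a path. Then $T_x$ consists of idle nodes, nodes of one chain, and $O(1)$ other nodes. Neither idle vertices nor vertices of chains are near, so $T_x$ contains $O(1)$ near vertices.

By Lemma 7, a single node has $2^{O(\kappa\log\kappa)}$ possible intended values. By Lemma 8, we can therefore list $2^{O(\kappa^2)}$ assignments of $f$, $Z$ and colours on $T_x$ that include the intended one.

Apply Lemma 9. Whenever a bag contains a port $p$, add to it $X_p$ and the faces at $p$. The ports whose bags contain a given vortex vertex form a path in $R$, and the added faces are adjacent to $p$. So we obtain a tree decomposition of $R\cup G$.

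Every bag contains $O(g+b)$ near vertices. It has a computable list of $2^{O((g+b)\kappa^2)}$ assignments that includes the intended one.

Run the standard dynamic program, restricted to these lists. Assign each possible edge of $J$ to one bag containing its ends. A state consists of a listed assignment and, for each near vertex of the bag, the parity of the number of incident $J$-edges chosen in the subtree. Constraints 1–3 are checked within bags. Constraint 4 is checked at the topmost bag containing $v$.

If the program succeeds for some $\phi$, a solution exists. If a solution exists, the intended assignment makes it succeed for some $\phi$. The total time is $2^{O((g+b)\kappa^2)}n^{O(1)}$. ∎

## 10. Proof of Theorem 1

In this section, constants may depend on $H$. When we remove a vertex from a presented graph, we delete only its edges, so that the presentation remains valid.

**Lemma 10.** Let $G$ be the edge-disjoint union of $p$ subgraphs, called pieces. Let $S$ contain the terminals and all vertices lying in more than one piece. Then we can produce $(|S|+p)^{O(|S|)}$ families of instances such that the original instance is solvable if and only if all instances in some family are solvable. Each family has one instance per piece, on a subgraph of that piece and with terminals in $S$.

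*Proof.* For each solution path, guess the sequence of its vertices in $S$. For each consecutive pair, guess the piece containing the subpath between them. Merge consecutive subpaths assigned to the same piece.

In each piece, request the resulting subpaths and remove the vertices of $S$ not listed on them. The requested ends within a piece are distinct. Solutions in different pieces can meet only at the prescribed junctions, so they combine to a solution. Conversely, every solution is consistent with some guess. ∎

**Splitting the tree decomposition.** Apply (T6). Mark the root and, for each terminal, one node whose bag contains it. Close the marked set under lowest common ancestors. It has $O(k)$ nodes.

Let $T'$ be the minimal subtree containing the marked nodes. Delete from $T$ the $O(k)$ edges of $T'$ incident with marked nodes. Assign each edge of $G$ to a resulting component that has a bag containing it. This defines $O(k)$ pieces.

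Let $S$ consist of the terminals and the adhesion sets of the deleted tree edges. Then $|S|=O(k)$, and Lemma 10 gives $2^{O(k\log k)}$ families.

A component without a marked node is incident with at most two deleted edges. Its piece has at most $2\eta$ vertices of $S$, so (T1) solves its instance.

Every other component consists of a marked node $t$ and the full subtrees at some of its children. Its instance has $O(k)$ terminals, all in $V_t$. For each such child, the edges of the instance in its subtree that have an end outside $V_t$ form a *flap*. A flap meets the rest of the piece only in the child's adhesion set. We solve each of these instances separately.

**Removing apices.** Guess the at most $2\eta$ solution edges incident with $A_t$, and delete all other edges at $A_t$. There are $n^{O(\eta)}$ guesses. Apply Lemma 10 again, with the following pieces:

- each flap containing a guessed edge;
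- each other guessed edge;
- the remainder.

Pieces of the first two kinds have boundedly many terminals, so (T1) solves them. The remainder has $O(k)$ terminals and no edges at apices, so we drop the apices. By (T6), each remaining flap attaches to at most three vertices or within one vortex bag.

**Flaps with at most three attachments.** Replace such a flap by the edges $uv$ between attachments for which it contains a $u$–$v$ path internally disjoint from $V_t$. These are edges of the torso.

Every old solution gives a new one. Conversely, take a new solution with the fewest edges and expand its new edges into paths. Two of its edges that come from the same flap have the form $uv,vu'$. If their paths met internally, then $uu'$ would also be an edge, giving a shorter solution. So the expansion is a solution.

**Flaps attached within a vortex bag.** Assign each remaining flap to a bag $X$ containing its attachments. For each $X$, take the union of $X$ and its flaps. Use (T1) to compute all patterns of linkages in this graph with ends in $X$, including those with one-vertex paths.

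There are only finitely many possible sets of patterns on at most $\eta$ vertices. Replace the union by a smallest graph containing $X$ with the same patterns, found by enumeration. Its size is bounded in terms of $\eta$, and the replacement preserves the answer. Add its vertices to the bag $X$.

The resulting graph has an $(\eta,\eta,d)$-presentation with $d$ depending only on $H$, and it has $O(k)$ terminals. Theorem 2 solves it in time $2^{O(k^2)}n^{O(1)}$. The guesses contribute a factor $2^{O(k\log k)}n^{O(\eta)}$. As before, the paths are recovered by deleting edges one at a time. This proves Theorem 1. ∎

## References

1. I. Adler, S. G. Kolliopoulos, P. K. Krause, D. Lokshtanov, S. Saurabh, D. M. Thilikos. Irrelevant vertices for the planar Disjoint Paths Problem. *J. Combin. Theory B* 122 (2017).
2. I. Adler, P. K. Krause. A lower bound on the tree-width of graphs with irrelevant vertices. arXiv:1901.04325.
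3. D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos, S. Wiederrecht. Optimal bounds for the $k$-Disjoint Paths problem. arXiv:2605.14902.
4. K. Cho, E. Oh, S. Oh. Parameterized algorithm for the disjoint path problem on planar graphs: exponential in $k^2$ and linear in $n$. SODA 2023.
5. K. Cho, E. Oh, S. Wiederrecht. Linear-time FPT algorithm for Surface Disjoint Paths via surface cutting. arXiv:2609.29324.
6. E. D. Demaine, M. Hajiaghayi, K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. FOCS 2005.
7. R. Diestel, K. Kawarabayashi, T. Müller, P. Wollan. On the excluded minor structure theorem for graphs of large tree-width. *J. Combin. Theory B* 102 (2012).
8. V. Dujmović, G. Joret, P. Micek, P. Morin, T. Ueckerdt, D. R. Wood. Planar graphs have bounded queue-number. *J. ACM* 67 (2020).
9. P. A. Golovach, G. Stamoulis, D. M. Thilikos. Combing a linkage in an annulus. arXiv:2207.04798.
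10. M. Gorsky, M. T. Seweryn, S. Wiederrecht. Polynomial bounds for the Graph Minor Structure Theorem. arXiv:2504.02532.
11. M. Grohe, K. Kawarabayashi, B. Reed. A simple algorithm for the graph minor decomposition: logic meets structural graph theory. SODA 2013.
12. Q.-P. Gu, H. Tamaki. Improved bounds on the planar branchwidth with respect to the largest grid minor size. *Algorithmica* 64 (2012).
13. T. Korhonen, Mi. Pilipczuk, G. Stamoulis. Minor containment and disjoint paths in almost-linear time. FOCS 2024.
14. D. Lokshtanov, P. Misra, Mi. Pilipczuk, S. Saurabh, M. Zehavi. An exponential time parameterized algorithm for planar disjoint paths. STOC 2020.
15. D. Marx, Ma. Pilipczuk, Mi. Pilipczuk. Pattern-sparse tree decompositions in $H$-minor-free graphs. arXiv:2603.29825.
16. F. Mazoit. A single exponential bound for the redundant vertex theorem on surfaces. arXiv:1309.7820.
17. J. Nederlof. Detecting and counting small patterns in planar graphs in subexponential parameterized time. STOC 2020.
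18. N. Robertson, P. D. Seymour. Graph Minors XIII: The disjoint paths problem. *J. Combin. Theory B* 63 (1995).
19. N. Robertson, P. D. Seymour. Graph Minors XVI: Excluding a non-planar graph. *J. Combin. Theory B* 89 (2003).
20. N. Robertson, P. D. Seymour. Graph Minors XXI: Graphs with unique linkages. *J. Combin. Theory B* 99 (2009).
21. A. Schrijver. Finding $k$ disjoint paths in a directed planar graph. *SIAM J. Comput.* 23 (1994).
22. M. Włodarczyk, M. Zehavi. Planar Disjoint Paths, treewidth, and kernels. FOCS 2023; arXiv:2307.06792.
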